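\documentclass[reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^{n+1}}
\newcommand{\cH}{\mathcal H}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}

\title[Asymptotic Plateau problem with arbitrary boundary]
{The Asymptotic Plateau Problem in Hyperbolic Space with Arbitrary Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $f(\kappa)=\sigma\in(0,1)$ in hyperbolic space for a general concave curvature function, with no geometric condition on the asymptotic boundary. Every closed embedded $C^2$ hypersurface at infinity bounds a viscosity solution which is smooth outside a compact set. For almost every $\sigma$, and also for every $\sigma$ and almost every parallel boundary, the solution has locally finite area and its singular set has $n$-dimensional measure zero. For strictly star-shaped boundaries it is smooth for every $\sigma$. Singularities cannot be avoided in general: for the $p$-convex product operator with $7\le p\le n-1$ we find an analytic boundary with no smooth solution. The main tool is a maximum principle for the power of a point with respect to inscribed Euclidean balls. It requires neither a gradient bound nor smoothness.
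\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and identify $\HH$ with the half-space $\{x_{n+1}>0\}$ carrying the metric $x_{n+1}^{-2}|dX|^2$. Its ideal boundary is $S^n=\R^n\cup\{\infty\}$. Let $\Omega\subset\R^n$ be a bounded open set with $C^2$ boundary $\Gamma$. Any finite disjoint union of closed embedded $C^2$ hypersurfaces arises in this way. Given $\sigma\in(0,1)$, the asymptotic Plateau problem asks for a closed region $E\subset\HH$ whose boundary $\Sigma$ satisfies
\begin{equation}\label{eq:main}
f(\kappa[\Sigma])=\sigma,\qquad
\partial_\infty E=S^n\setminus\Omega,\qquad
\partial_\infty(\HH\setminus E)=\overline\Omega .
\end{equation}
In particular $\partial_\infty\Sigma=\Gamma$. The principal curvatures are taken with respect to the normal pointing into $E$. For a vertical graph over $\Omega$ this is the upward normal.

Throughout, $K\subsetneq\R^n$ is an open convex symmetric cone containing the positive cone, and $f\in C^\infty(K)\cap C(\overline K)$ is symmetric, concave and homogeneous of degree one, with
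\begin{equation}\label{eq:structure}
f>0\text{ and }f_i>0\ \text{ in }K,\qquad f=0\ \text{ on }\partial K,\qquad f(1,\dots,1)=1 .
\end{equation}
Examples are the normalized curvatures $H_k^{1/k}$, the quotients $(H_k/H_l)^{1/(k-l)}$, and
\begin{equation}\label{eq:p}
f(\kappa)=\frac1p\prod_{|I|=p}\Big(\sum_{i\in I}\kappa_i\Big)^{1/\binom np}
\end{equation}
on the cone where all $p$-fold sums are positive.

Two cases are understood for arbitrary $\Gamma$. For the mean curvature, Anderson \cite{An}, Hardt--Lin \cite{HL} and Tonegawa \cite{To} used geometric measure theory to obtain solutions that are regular near infinity and have a small interior singular set. When $K$ is the positive cone, solutions are necessarily vertical graphs, and existence is due to Guan--Spruck--Xiao \cite{GSX}.

For the other cones the theory has been developed for vertical graphs over mean-convex domains. There Guan--Spruck \cite{GS10} treated general $f$ for $\sigma>\sigma_0\approx0.37$, and Xiao \cite{Xi} lowered the threshold. The full range of $\sigma$ was recently obtained for $H_k$ by Mei--Yan \cite{MY} (see also Wang \cite{Wa}), and for \eqref{eq:p} by Shi--Sui \cite{SS}. In these works mean convexity supplies the angle bound $\nu^{n+1}\ge\sigma$, on which the curvature estimates rest. For a general boundary one cannot expect a graph, and for a general $f$ no variational structure is available.

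We remove the condition on the boundary. Viscosity solutions of \eqref{eq:main} are defined in Section~\ref{sec:prelim}. A point of $\Sigma$ is \emph{regular} if $E$ is a smooth closed domain near it. At such points $\kappa\in K$ and the equation holds classically. The remaining points form the closed set $\Sing\Sigma$. Our main result is as follows.

\begin{thm}[Arbitrary boundary]\label{thm:A}
Let $\Omega\subset\R^n$ be a bounded open set with $C^2$ boundary. For every $\sigma\in(0,1)$, problem \eqref{eq:main} has a viscosity solution $\Sigma=\Sigma_\sigma(\Omega)$ whose singular set is compact. Moreover:
\begin{enumerate}
\item[(a)] For almost every $\sigma\in(0,1)$,
\begin{equation}\label{eq:ae}
\cH^n(\Sing\Sigma)=0,\qquad \int_{\Sigma\cap V}(1+|\kappa|)\,d\cH^n<\infty
\quad\text{for all compact }V\subset\HH .
\end{equation}
\item[(b)] Let $\Omega_\tau=\{x\in\Omega:\dist(x,\Gamma)>\tau\}$. For every $\sigma\in(0,1)$, the solution $\Sigma_\sigma(\Omega_\tau)$ satisfies \eqref{eq:ae} for almost every small $\tau>0$.
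\end{enumerate}
\end{thm}

The singular set is empty for star-shaped domains, and more generally for spiral-shaped ones. For the mean curvature, the star-shaped case is due to Guan--Spruck \cite{GS00}.

\begin{thm}\label{thm:B}
Suppose in addition that $\langle x+Jx,\mathbf n_\Gamma\rangle>0$ on $\Gamma$ for some skew-symmetric matrix $J$, where $\mathbf n_\Gamma$ is the outer normal of $\Omega$. Then for every $\sigma\in(0,1)$ the hypersurface $\Sigma_\sigma(\Omega)$ is smooth, complete and properly embedded, with bounded principal curvatures. It is the only smooth solution of \eqref{eq:main}.
\end{thm}

On the other hand, the smooth existence theorem of \cite{SS} does not extend to all boundaries, even if non-graphical hypersurfaces are allowed.

\begin{thm}\label{thm:C}
Let $f$ be given by \eqref{eq:p} with $7\le p\le n-1$. For every sufficiently small $\sigma>0$ there is a domain $\Omega$, with analytic boundary diffeomorphic to $S^3\times S^{n-4}$, for which \eqref{eq:main} has exactly one viscosity solution. This solution has exactly one singular point.
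\end{thm}

We do not know whether singularities occur for $2\le p\le6$, or whether they can persist for a set of $\sigma$ of positive measure. We do not prove a bound below $n$ for the Hausdorff dimension of the singular set.

To state the key estimate, apply an inversion centered at a point of $\Omega$. This is an isometry of $\HH$, and it maps $S^n\setminus\overline\Omega$ onto a bounded open set $\Omega^*$. From now on we work in this position, so that $E$ is bounded and $\partial_\infty E=\overline{\Omega^*}$. For a bounded set $E\subset\HH$ define
\begin{equation}\label{eq:power}
P_E(Z)=\sup\big\{R^2-|Z-c|^2:\ B_R(c)\subset E\big\},
\end{equation}
where $B_R(c)$ is an open \emph{Euclidean} ball.

\begin{thm}\label{thm:D}
Let $E\subset E'$ be the regions constructed in Theorem~\ref{thm:A} for two boundaries and two curvatures $\sigma\le\sigma'$. Then for every $\delta>0$,
\[
\inf_{E\cap\{x_{n+1}\ge\delta\}}P_{E'}=\inf_{E\cap\{x_{n+1}=\delta\}}P_{E'} .
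\]
\end{thm}

If $E'$ is a slight enlargement of $E$, then on $\partial E$ the function $P_{E'}$ is about twice the inscribed radius times the normal displacement. Theorem~\ref{thm:D} is therefore a curvature estimate in which the speed of a monotone family of solutions replaces the angle function. By the coarea formula, this speed is integrable on almost every member of the family.

Maximum principles for the inscribed radius of smooth flows were proved by Andrews \cite{And} and Andrews--Langford--McCoy \cite{ALM}, and in hyperbolic space by Andrews--Han--Li--Wei \cite{AHLW}. Our proof is closer to the convex envelope method of Alvarez--Lasry--Lions \cite{ALL}. Its new feature is that each contact point is moved at a speed proportional to its height, which makes the ambient curvature terms cancel exactly. For regularity we adapt Savin's arguments \cite{Sa07,Sa10} to our sets, which are not known to be graphs. Savin's theorem was combined with almost everywhere twice differentiability by Shankar--Yuan \cite{SY}. The use of one-sided perturbations to improve regularity goes back to Hardt--Simon \cite{HS}. The example in Theorem~\ref{thm:C} is modeled on the minimizing cones of \cite{BDG,La}, with a barrier of the type used in \cite{DP}.

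Section~\ref{sec:prelim} constructs the solution, and Section~\ref{sec:balls} proves Theorem~\ref{thm:D}. Section~\ref{sec:flat} gives a regularity criterion. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:interior}, and Theorem~\ref{thm:C} in Section~\ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

Balls, distances and derivatives are Euclidean unless stated otherwise.

\subsection{Viscosity solutions}
For a symmetric matrix $A$, put $F(A)=f(\lambda(A))$ if $\lambda(A)\in K$, and $F(A)=0$ otherwise. Then $F$ is continuous and nondecreasing, and it is concave on the convex cone $\{F>0\}$. On that cone, concavity and symmetry give $F(A)\le\operatorname{tr}A/n$.

Let $\rho$ be a $C^2$ function with $D\rho\ne0$. The hyperbolic shape operator of its level sets, for the normal along $D\rho$, is
\begin{equation}\label{eq:A}
A[\rho]=\frac{-x_{n+1}D^2\rho+\rho_{n+1}I}{|D\rho|}\quad\text{restricted to }(D\rho)^\perp .
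\end{equation}
A closed set $E\subset\HH$ is a \emph{$\sigma$-subsolution} if $F(A[\rho])\le\sigma$ at every local minimum of $\rho|_E$, for every such $\rho$. It is a \emph{$\sigma$-supersolution} if $F(A[\rho])\ge\sigma$ at every local maximum of $\rho$ on the closure of $\HH\setminus E$. See \cite{Wh} for a similar notion. We call $\partial E$ a \emph{viscosity solution} of \eqref{eq:main} if $E$ has both properties and the stated ideal boundaries. For smooth $E$ this is the classical notion.

We may assume that the extrema are strict, by adding a quartic term to $\rho$. Strict extrema persist under approximation. Hence the closure of a union of $\sigma$-subsolutions is a $\sigma$-subsolution. The same holds for the upper limit (the set of all subsequential limit points) of $\sigma_j$-subsolutions with $\sigma_j\to\sigma\ge0$.

\subsection{Barriers}
Let $B\subset\R^n$ be an open ball with center $y$ and radius $\varrho$, and let $|s|<1$. Denote by $B^s$ the part in $\HH$ of the ball with center $(y,sR)$ and radius $R=\varrho/\sqrt{1-s^2}$. By \eqref{eq:A}, $\partial B^s$ is umbilic with curvature $s$ for the inner normal.

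\begin{lemma}\label{lem:barrier}
Let $E$ be a bounded $\sigma$-subsolution with $\partial_\infty E\subset\overline{\Omega^*}$. If $B\supset\Omega^*$, then $E\subset\overline{B^\sigma}$. If $B\cap\Omega^*=\emptyset$, then $E\cap B^{-\sigma}=\emptyset$. If $\partial E$ is a viscosity solution and $B\subset\Omega^*$, then $B^\sigma\subset E$.
\end{lemma}

\begin{proof}
Take $s>\sigma$ and use dilations about $(y,0)$. In the first case, shrink large dilates of $B^s$ toward $B^s$. In the second, expand small dilates of $B^{-s}$ toward $B^{-s}$. A first contact with $E$ would occur inside $\HH$ and would give $s\le\sigma$. Now let $s\downarrow\sigma$. In the third case, expand small dilates of $B^s$ with $0<s<\sigma$ and use the supersolution property.
\end{proof}

\subsection{The maximal solution}
Let $E_\sigma=E_\sigma(\Omega^*)$ be the closure of the union of all bounded $\sigma$-subsolutions with ideal boundary in $\overline{\Omega^*}$. By Lemma~\ref{lem:barrier} it is the largest such subsolution. It increases with $\sigma$ and with $\Omega^*$. We call it the \emph{maximal solution} and set $\Sigma_\sigma(\Omega)=\partial E_\sigma$.

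Call a bounded open set $G\subset\HH$ \emph{$\sigma$-convex} if near each $X\in\partial G\cap\HH$ it lies in $\{\rho>0\}$ for some $C^2$ function with $\rho(X)=0$, $D\rho(X)\ne0$ and $F(A[\rho](X))>\sigma$. Let $\mathcal G_\sigma$ be the family of $\sigma$-convex sets containing $E_\sigma$. It is closed under finite intersections.

\begin{lemma}\label{lem:perron}
The boundary of $E_\sigma$ is a viscosity solution of \eqref{eq:main}, and
\[
E_\sigma=\HH\cap\bigcap_{G\in\mathcal G_\sigma}\overline G .
\]
\end{lemma}

\begin{proof}
The set $E_\sigma$ contains $B^\sigma$ for every $B\subset\Omega^*$. With Lemma~\ref{lem:barrier}, this gives the ideal boundary conditions.

Suppose that $\rho$ has a strict local maximum $0$ at $X$ on the closure of $\HH\setminus E_\sigma$, and that $F(A[\rho])<\sigma$ on a small closed ball $B$ about $X$. For small $\epsilon>0$, the set $E_\sigma\cup(B\cap\{\rho\ge-\epsilon\})$ agrees with $E_\sigma$ near $\partial B$. It is a strictly larger subsolution, which is impossible. Thus $E_\sigma$ is a supersolution.

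Let $E'\supset E_\sigma$ be the intersection in the statement. The barriers of Lemma~\ref{lem:barrier} with $s>\sigma$ show that $\mathcal G_\sigma\ne\emptyset$ and $\partial_\infty E'\subset\overline{\Omega^*}$. It remains to show that $E'$ is a subsolution. Otherwise some $\rho|_{E'}$ has a strict local minimum $0$ at a point $X$, with $F(A[\rho])>\sigma$ on a small closed ball $B$ about $X$. By compactness there are $\epsilon>0$ and $G\in\mathcal G_\sigma$ with $\rho>\epsilon$ on $\overline G\cap\partial B$. Since $\rho|_{E_\sigma}$ has no local minimum inside $B$, we have $\rho>\epsilon$ on $E_\sigma\cap B$. Hence $G\setminus(B\cap\{\rho\le\epsilon\})$ belongs to $\mathcal G_\sigma$. Its closure misses $X$, a contradiction.
\end{proof}

\section{A maximum principle for inscribed balls}\label{sec:balls}

\begin{prop}\label{prop:power}
Let $G$ be $\sigma$-convex and let $E$ be a $\sigma$-subsolution. Then $P_G|_E$ has no local minimum in $G$.
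\end{prop}

\begin{proof}
Put $d=\dist(\cdot,\R^{n+1}\setminus G)$. On $G$ the function $P_G(Z)=\max_c\,(d(c)^2-|Z-c|^2)$ is positive and continuous. If $Z'=\sum t_i'X_i'$ is a convex combination of points outside $G$, then
\begin{equation}\label{eq:variance}
P_G(Z')\le\sum t_i'|X_i'-c|^2-|Z'-c|^2\qquad\text{for every }c,
\end{equation}
because the right side does not depend on $c$.

\emph{Step 1: the optimal ball.} Fix $Z\in G$ and a maximizing center $c$. Put $R=d(c)$ and $r=|Z-c|<R$. The point $Z$ lies in the convex hull of $\partial B_R(c)\setminus G$. Indeed, otherwise some vector $v$ has $\langle v,X-Z\rangle<0$ on this compact set, and moving $c$ along $v$ increases $d(c)^2-|Z-c|^2$. So we can write $Z=\sum t_iX_i$ with $t_i>0$, $\sum t_i=1$ and $X_i\in\partial B_R(c)\setminus G$. Let $u>0$ and $u_i\ge0$ be the heights of $Z$ and $X_i$, and set
\[
\theta_i=t_iu_i/u,\qquad\text{so that}\qquad\sum\theta_i=1 .
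\]

Suppose $u_i>0$. The supporting hypersurface $\{\rho=0\}$ at $X_i$ lies outside $G$ and is tangent to the ball. Parametrize it by $X_i(\eta)$ as a graph over $T_i=(X_i-c)^\perp$. If $\tilde A_i$ is its Euclidean shape operator at $X_i$, then
\[
|X_i(\eta)-c|^2=R^2+Q_i(\eta)+o(|\eta|^2),\qquad Q_i=I-R\tilde A_i\ge0 .
\]
Here and below we identify quadratic forms with symmetric operators. By \eqref{eq:A}, the hyperbolic shape operator $A_i$ satisfies
\begin{equation}\label{eq:Ai}
RA_i=c_{n+1}I-u_iQ_i,\qquad F(A_i)>\sigma .
\end{equation}

\emph{Step 2: moving the contact points.} Let $V$ be the span of the differences $X_i-X_j$, and let $\pi$ be the orthogonal projection onto $V^\perp$. The vectors $X_i-c$ and $Z-c$ have the same projection $b$. Write $X_i-c=b+v_i$ and $Z-c=b+v$. Then $|v_i|>|v|$, since $R>r$. Define linear maps $C_i:\R^{n+1}\to T_i$ by
\[
C_i\xi=\pi\xi-\langle\xi,b\rangle\frac{v_i}{|v_i|^2}.
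\]
If $\xi\perp Z-c$, then $|\langle\xi,b\rangle|=|\langle\xi,v\rangle|\le|\xi-\pi\xi|\,|v_i|$. Therefore
\begin{equation}\label{eq:contraction}
|C_i\xi|\le|\xi|\qquad\text{whenever }\xi\perp Z-c .
\end{equation}

For small $\xi$, put $X_i'=X_i\big(\frac{u_i}uC_i\xi\big)$ if $u_i>0$, and $X_i'=X_i$ if $u_i=0$. The vector $\xi-\sum\theta_iC_i\xi$ lies in $V$. It therefore equals $\sum\ell_i(\xi)X_i$ for some linear functions $\ell_i$ with $\sum\ell_i=0$. With $t_i'=t_i+\ell_i(\xi)$ we obtain $\sum t_i'X_i'=Z+\xi+O(|\xi|^2)$. The inverse function theorem and \eqref{eq:variance} now give
\begin{equation}\label{eq:upper}
P_G(Z+\xi)\le R^2-|Z+\xi-c|^2+Q(\xi)+o(|\xi|^2),\qquad
Q=\sum_{u_i>0}t_i\frac{u_i^2}{u^2}\,C_i^TQ_iC_i,
\end{equation}
with equality at $\xi=0$.

\emph{Step 3: concavity.} Our choice of speeds yields the identity
\[
M:=c_{n+1}I-uQ=\sum_{u_i>0}\theta_i\big(c_{n+1}I-u_iC_i^TQ_iC_i\big).
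\]
Let $T$ be any hyperplane orthogonal to $Z-c$. By \eqref{eq:contraction}, the restriction $C:T\to T_i$ of $C_i$ is a contraction. The operator $C^TQ_iC$ has the same eigenvalues as $Q_i^{1/2}CC^TQ_i^{1/2}\le Q_i$. So on $T$, the ordered eigenvalues of the $i$th bracket dominate those of $RA_i$. By \eqref{eq:Ai} and concavity,
\begin{equation}\label{eq:M}
F(M|_T)>R\sigma .
\end{equation}

\emph{Step 4: conclusion.} Suppose that $P_G|_E$ has a local minimum at $Z$. If $r>0$, then by \eqref{eq:upper} so does $\rho=-|Z+\xi-c|^2+Q(\xi)+\epsilon|\xi|^2$. Formula \eqref{eq:A} gives $A[\rho](Z)=(M-u\epsilon I)|_T/r$. For small $\epsilon>0$, \eqref{eq:M} gives $F(A[\rho])>\sigma$, a contradiction.

If $r=0$, then $c_{n+1}=u$ and \eqref{eq:M} holds for all hyperplanes. It remains true for $M'=M-\epsilon I$ with $\epsilon$ small. By \eqref{eq:upper}, $M'(\xi)<0$ for all small $\xi\ne0$ with $Z+\xi\in E$. Choose $e$ with $M'(e)>0$. For small $s>0$, the function $\rho=-M'(\xi+se)$ has a negative local minimum on $E$, at a point which tends to $Z$ as $s\to0$. At that point $D\rho\ne0$ by homogeneity, and $D\rho\to0$. On $(D\rho)^\perp$ we have $|D\rho|A[\rho]=2uM'+o(1)$. Hence $F(A[\rho])\to\infty$, again a contradiction.
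\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $m$ be the infimum on the right. Let $G\supset E'$ be $\sigma'$-convex. By Proposition~\ref{prop:power}, the minimum of $P_G$ on the compact set $E\cap\{x_{n+1}\ge\delta\}$ is attained at height $\delta$, where $P_G\ge P_{E'}\ge m$. Fix $Z$ in this set. The pairs $(c,R)$ with $R\ge0$, $B_R(c)\subset G$ and $R^2-|Z-c|^2\ge m$ form a nonempty compact set. As $G$ varies, these sets have the finite intersection property. By Lemma~\ref{lem:perron}, a common element is a ball in $E'$. Thus $P_{E'}(Z)\ge m$.
\end{proof}

\section{A regularity criterion}\label{sec:flat}

In this section $E$ is a maximal solution, and $\sigma$ lies in a fixed compact subinterval of $(0,1)$. Constants may depend on this interval and on $f$. We use Cartesian coordinates $(y,t)\in\R^n\times\R$ whose $t$-axis has arbitrary direction. The words above and below refer to $t$.

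\subsection{Flat pieces are graphs in measure}

\begin{lemma}\label{lem:overhang}
Let the origin have height in $[1/2,2]$, and let $0<h\le\varrho\le1/20$. Suppose that $\{t\ge h\}\subset E\subset\{t\ge-h\}$ in the cylinder $\mathcal C=\{|y|<2\varrho,\ |t|<4h\}$. Let $\mathcal N$ be the set of $y\in B_\varrho$ over which some point of $\mathcal C\cap E$ lies below some point of $\mathcal C\setminus E$. Then
\[
|\mathcal N|\le C(\varrho+h/\varrho)\varrho^n .
\]
\end{lemma}

\begin{proof}
Let $W=\{|y|<\varrho,\ |t|<3h\}$. Choose open sets $O_j\supset E$ of locally finite perimeter, within distance $1/j$ of $E$. Let $F_j$ minimize the hyperbolic perimeter in $\mathcal C$ among sets with $O_j\subset F_j\subset O_j\cup W$. Let $E^*$ be the upper limit of the supports of the $F_j$. Then $E\subset E^*\subset E\cup\overline W$.

We claim that $E^*$ is a subsolution. At points of $E$ this is inherited from $E$. Suppose that $\rho|_{E^*}$ has a strict local minimum $0$ at $X\notin E$, with $F(A[\rho])>\sigma$. The level sets of $\rho$ then have positive mean curvature in a small ball $B$ about $X$, and $B$ misses $O_j$ for large $j$. For small $\epsilon$ and infinitely many $j$, the cap $F_j\cap B\cap\{\rho<\epsilon\}$ has positive measure and compact support in $B$. Apply the divergence theorem on this cap to the unit normal field of the level sets. It shows that, for almost every such $\epsilon$, removing the cap strictly decreases the perimeter. This proves the claim, and maximality gives $E^*=E$.

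Compare $F_j$ with $O_j\cup W$. The top of $W$ lies in $O_j$, and the conformal factor varies by a ratio $1+O(\varrho)$. So the Euclidean perimeter of $F_j$ in $W$ is at most
\[
(1+C\varrho)\big(|B_\varrho|+Ch\varrho^{n-1}\big).
\]
On the other hand, $F_j$ contains a neighborhood of each point of $E$, and it eventually misses a neighborhood of each point outside $E$. Hence its indicator function eventually has variation at least $1$ along almost every line $\{y=\text{const}\}$ in $W$, and at least $3$ if $y\in\mathcal N$. By slicing and Fatou's lemma, the lower limit of the perimeters is at least $|B_\varrho|+2|\mathcal N|$.
\end{proof}

\subsection{Improvement of flatness}

\begin{prop}\label{prop:eps}
For each $\Lambda$ there is $\epsilon_0>0$ with the following property. Let the origin have height $1$. Let $q$ be a quadratic form with $|D^2q|\le\Lambda$ and $F(A[t-q])=\sigma$ at the origin. Suppose that $r\le\epsilon_0^2$ and
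\[
\{t\ge q+\epsilon_0r^2\}\subset E\subset\{t\ge q-\epsilon_0r^2\}
\quad\text{in }\mathcal C_r=\{|y|<r,\ |t|<r\}.
\]
Then $E=\{t\ge v(y)\}$ in $\mathcal C_{r/4}$, where $v$ is a smooth admissible solution. All derivatives of $v$ are bounded in terms of $r$ and $\Lambda$.
\end{prop}

\begin{proof}
Within $\mathcal C_r$, let $v^-(y)$ be the least $t$ with $(y,t)\in E$. Let $v^+(y)$ be the greatest $t$ with $(y,t)$ in the closure of the complement of $E$. Then $v^-\le v^+$. The function $v^-$ is lower semicontinuous, and $F(A[t-\varphi])\le\sigma$ wherever $\varphi$ touches it from below. The function $v^+$ has the symmetric properties.

\emph{Claim.} There are $\theta,\epsilon_1\in(0,1)$ such that the following holds when $r\le\epsilon_1$. Let $B_\varrho(y_0)\subset B_r$ and $\sqrt\varrho\le\epsilon\le\epsilon_1$. Let $\bar q$ be a quadratic polynomial which solves the equation at $y_0$ and satisfies
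\[
|\bar q|+|D\bar q|\le\epsilon_1,\qquad|D^2\bar q|\le\Lambda+1,\qquad
|v^\pm-\bar q|\le\epsilon\varrho^2\quad\text{on }B_\varrho(y_0).
\]
Then some quadratic polynomial $q'$ solving the equation at $y_0$ satisfies $|v^\pm-q'|\le\epsilon\theta^{1/2}(\theta\varrho)^2$ on $B_{\theta\varrho}(y_0)$.

Consider a sequence of such configurations with $\epsilon_1\to0$, and put
\[
w_j^\pm(y)=\frac{(v^\pm-\bar q)(y_0+\varrho y)}{\epsilon\varrho^2},\qquad y\in B_1 .
\]
The curvatures of the graphs of $\bar q$ at $y_0$ stay in a compact subset of $K$, and $\varrho=o(\epsilon)$. Linearize the equation and pass to a subsequence. We obtain a constant positive matrix $(a^{kl})$, with ellipticity controlled by $\Lambda$, such that
\begin{equation}\label{eq:linear}
\sum a^{kl}\varphi_{kl}\le o(1)\quad\text{wherever $\varphi$ touches $w_j^-$ from below.}
\end{equation}
This is uniform over $\varphi$ whose first and second derivatives obey any fixed bound. The reverse inequality holds for $w_j^+$. We may assume that the epigraphs of $w_j^-$ and the subgraphs of $w_j^+$ converge locally in the Hausdorff sense, to those of functions $w^-\le w^+$. After a linear change of variables, $w^-$ is superharmonic and $w^+$ is subharmonic.

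We show that $w^-=w^+$ at every common Lebesgue point $y_1$. Suppose that $w^-(y_1)<w^+(y_1)$, and fix a small $\eta>0$. For some small $s$ and all large $j$, we have $w_j^-\ge w^-(y_1)-\eta^2$ on $\overline B_{2s}(y_1)$. Moreover, each point of $\overline B_s(y_1)$ is within $\eta s$ of a point where $w_j^-\le w^-(y_1)+\eta^2$. For $y'\in\overline B_s(y_1)$, minimize $w_j^-(y)+|y-y'|^2/s^2$ over $\overline B_{2s}(y_1)$. Let $T_j^-$ be the set of all minimum points. Then
\begin{equation}\label{eq:contact}
T_j^-\subset B_{(1+2\eta)s}(y_1),\quad
w_j^-\le w^-(y_1)+2\eta^2\ \text{ on }T_j^-,\quad
|T_j^-|\ge(1-o(1))|B_s| .
\end{equation}
The first two assertions are immediate. For the third, suppose first that $w_j^-$ is semiconcave. Almost everywhere on $T_j^-$ it is twice differentiable, with Hessian at least $-2s^{-2}I$. Apply \eqref{eq:linear} with the eigenvalues of this Hessian truncated at $4ns^{-2}$. We find that no truncation takes place and that $\Delta w_j^-\le o(1)$. The map $y\mapsto y+\frac{s^2}2Dw_j^-$ is Lipschitz on $T_j^-$ and covers $B_s(y_1)$. By the arithmetic--geometric mean inequality its Jacobian is at most $1+o(1)$, so the area formula gives the assertion. The general case follows by inf-convolution, as in \cite{Sa07}: this preserves \eqref{eq:linear}, and limits of minimum points are minimum points.

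For $w^+$ we need contact points that lie outside $E$. By Lemma~\ref{lem:perron}, there is $G\in\mathcal G_\sigma$ missing any given compact subset of $\HH\setminus E$. Take this subset to consist of the graph of $\bar q-2\epsilon\varrho^2$ over the ball in question, together with a sufficiently dense finite set of points at rescaled level at least $w^+(y_1)-\eta^2$. The function $v_G(y)=\max\{t:(y,t)\in\mathcal C_r\setminus G\}$ is upper semicontinuous and is at most $v^+$. Since $G$ is $\sigma$-convex, $v_G$ satisfies the same viscosity inequality as $v^+$. The preceding argument, applied to $v_G$, gives a set $T_j^+$ with the properties symmetric to \eqref{eq:contact}.

If $\eta$ is small, then $|T_j^+\cap T_j^-|\ge|B_s|/2$ for large $j$. Over each point of this intersection, a point of $E$ lies below a point outside $E$. This contradicts Lemma~\ref{lem:overhang}, applied to cylinders whose radius and ratio of height to radius both tend to zero.

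Thus $w^+=w^-$ almost everywhere. Both are then equal to one harmonic function $w$, and $w_j^\pm\to w$ locally uniformly. In the original variables, $w$ differs from its second-order Taylor polynomial by at most $C\theta^3\le\theta^{5/2}/2$ on $B_\theta$, for some $\theta=\theta(\Lambda)$. Add the rescaled Taylor polynomial to $\bar q$. The result solves the equation at $y_0$ up to $o(\epsilon)$, and a term $o(\epsilon)|y-y_0|^2$ removes the error. This proves the claim.

Now take $\epsilon_0\ll\epsilon_1$ and $y_0\in B_{r/2}$. After a correction $O(r)|y-y_0|^2$, the form $q$ solves the equation at $y_0$. Iterate the claim, starting from $\varrho=r/2$ and $\epsilon=C\epsilon_0$. The changes in the coefficients form a geometric series, so the hypotheses persist. We get a polynomial $q_{y_0}$ with $|v^\pm-q_{y_0}|\le C\epsilon_0r^{-1/2}|y-y_0|^{5/2}$. Hence $v^+=v^-$ is an admissible $C^{2,1/2}$ solution, and Schauder theory completes the proof.
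\end{proof}

\subsection{Regularity near infinity}

\begin{cor}\label{cor:infinity}
There is $\delta>0$ such that $\Sigma=\partial E$ is regular in $\{x_{n+1}\le4\delta\}$. There it is a graph with uniform bounds on hyperbolic balls of fixed radius. Its Euclidean unit normal is $(\sqrt{1-\sigma^2}\,\mathbf n^*,\sigma)+o(1)$ as $x_{n+1}\to0$, where $\mathbf n^*$ is the inner normal of $\Omega^*$ at the nearest boundary point. These statements are uniform over domains with uniform interior and exterior balls.
\end{cor}

\begin{proof}
Take points of such hypersurfaces with heights tending to zero, and move them to $(0,1)$ by translations and dilations. By Lemma~\ref{lem:barrier} the rescaled ideal boundaries stay at bounded distance. So a subsequence of the domains converges to a half-space. Consider the sets $B^\sigma$ with $B$ in this half-space, and the sets $B^{-\sigma}$ with $B$ in its complement. They fill the two sides of a half-hyperplane with normal $(\sqrt{1-\sigma^2}\,\mathbf n^*,\sigma)$. By Lemma~\ref{lem:barrier}, Proposition~\ref{prop:eps} eventually applies with $q=0$ and $r=\epsilon_0^2$. Its bounds make the convergence smooth.
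\end{proof}

\section{Interior regularity}\label{sec:interior}

Fix a small $\delta$ as in Corollary~\ref{cor:infinity}. Every point of $E$ at height $\delta$ lies in a closed ball contained in $E$, of a fixed radius $\varrho_0\le\delta/4$. Let $E'\supset E$ be as in Theorem~\ref{thm:D}, and suppose that
\begin{equation}\label{eq:collar}
E'\text{ contains the $s$-neighborhood of }E\cap\{\delta/2\le x_{n+1}\le2\delta\}.
\end{equation}
The concentric balls of radius $\varrho_0+s$ then lie in $E'$. By Theorem~\ref{thm:D},
\begin{equation}\label{eq:sep}
P_{E'}\ge2\varrho_0s\qquad\text{on }E\cap\{x_{n+1}\ge\delta\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
The first assertion follows from Lemma~\ref{lem:perron} and Corollary~\ref{cor:infinity}. We prove (a) and (b) together. Let $E(\tau)$, $\alpha\le\tau\le\beta$, be the increasing family of maximal solutions. In case (a), $\tau$ is the curvature and $[\alpha,\beta]\subset(0,1)$. In case (b), $\tau$ is the small parameter of $\Omega_\tau$. By stability of subsolutions and maximality, $E(\tau)=\bigcap_{h>0}E(\tau+h)$ for $\tau<\beta$.

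\emph{Step 1: separation.} We check \eqref{eq:collar} for $E=E(\tau)$ and $E'=E(\tau+h)$, with $s=ch$.

In case (a), move $\partial E$ outward along its normal by $s\chi(x_{n+1})$. Here $\chi$ is a cutoff supported in $(\delta/4,4\delta)$ and equal to $1$ on $[\delta/3,3\delta]$. By Corollary~\ref{cor:infinity} the enlarged set is a $(\tau+Cs)$-subsolution, so it lies in $E(\tau+Cs)$.

In case (b), the horizontal translates of $\Omega^*_\tau$ by vectors of length at most $c'h$ lie in $\Omega^*_{\tau+h}$. By maximality, the same translates of $E$ lie in $E'$. This gives \eqref{eq:collar}, because near height $\delta$ the horizontal part of the normal is bounded away from zero.

In both cases \eqref{eq:sep} yields
\begin{equation}\label{eq:key}
P_{E(\tau+h)}\ge c_0h\qquad\text{on }E(\tau)\cap\{x_{n+1}\ge\delta\}.
\end{equation}

\emph{Step 2: the coarea formula.} On $\{x_{n+1}>\delta\}$, let $w(Z)$ be the least $\tau$ with $Z\in E(\tau)$, and let $w=\beta$ if there is none. Inscribed balls have bounded radius, so \eqref{eq:key} shows that $E(\tau+h)$ contains a ball of radius $ch$ about each point of $E(\tau)$ in this region. Hence $w$ is Lipschitz. For $\alpha<\tau<\beta$ we have $E(\tau)=\{w\le\tau\}$ and $\partial E(\tau)\subset\{w=\tau\}$ in this region.

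Let $\mathcal D$ be the set where $w$ is differentiable with $Dw\ne0$. By the coarea formula, for almost every $\tau$,
\begin{equation}\label{eq:coarea}
\cH^n(\{w=\tau\}\setminus\mathcal D)=0,\qquad
\int_{\{w=\tau\}}|Dw|^{-1}\,d\cH^n<\infty .
\end{equation}
Fix such a $\tau$, and write $E=E(\tau)$ and $\Sigma=\partial E$.

Let $Z\in\Sigma\cap\mathcal D$. By \eqref{eq:key} there is a ball $B_R(c)\subset E(\tau+h)$ with $R^2-|Z-c|^2\ge c_0h$. Differentiability gives $R-|Z-c|\le(1+o(1))h/|Dw(Z)|$. Letting $h\to0$, we find that
\begin{equation}\label{eq:ball}
E\text{ contains a ball of radius }\tfrac12c_0|Dw(Z)|\text{ whose boundary passes through }Z .
\end{equation}
The inner normal of this ball at $Z$ is $-Dw/|Dw|$.

\emph{Step 3: an inner quadric.} Cover $\Sigma\cap\mathcal D$ by countably many sets $S$ of the following kind. There are coordinates $(y,t)$, with $e=\partial_t$, and a number $\varrho>100\operatorname{diam}S$, such that for all $Z\in S$:
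\begin{itemize}
\item $E$ has an interior tangent ball of radius $\varrho$ at $Z$, with inner normal within $1/10$ of $e$;
\item $w(Z-se)>\tau+\varrho s$ for $0<s<\varrho$.
\end{itemize}
Near the projection $S'$ of $S$, let $g(y)$ be the infimum of the functions whose graphs are the lower halves of these spheres. Then $g$ is semiconcave and $\{g\le t\le g+\varrho\}\subset E$. The second property shows that $S$ lies in the graph of $g$.

By the theorems of Alexandrov and Lebesgue, $\cH^n$-almost every $Z_0\in S$ projects to a density point of $S'$ at which $g$ has a second-order Taylor polynomial $q$. Fix such a point. In $B_r(Z_0)$, the set $E$ contains $\{t\ge q+o(r^2)\}$.

\emph{Step 4: the same quadric from outside.} We show that $E\subset\{t\ge q-o(r^2)\}$ in $B_r(Z_0)$. Otherwise there are $\eta>0$, a sequence $r\to0$, and points $Z=(y,t)\in E\cap B_r(Z_0)$ with $t\le q(y)-\eta r^2$. Since $w$ is differentiable at $Z_0$, we have
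\[
t\ge q(y)-o(r),\qquad w(Z-re)\ge\tau+cr .
\]
Apply \eqref{eq:key} with $h=\varrho\eta r^2/4$. We get a closed ball $B\subset E(\tau+h)$ such that $Z$ divides every chord through it into two parts with product at least $c_1r^2$. Here $c_1=c_0\varrho\eta/4$. Since $Z-re\notin B$, it follows that $Z+c_1re\in B$.

Consider the hyperplane through $Z$ parallel to the tangent plane of the graph of $q$ at $y$. It meets $B$ in an $n$-ball of radius at least $\sqrt{c_1}\,r$. This ball contains a closed $n$-ball $\Delta\ni Z$ of radius $\epsilon r$. We fix $\epsilon$ so small that $\Delta$ lies below $q-\eta r^2/2$. By convexity, $B$ contains the cone with base $\Delta$ and vertex $Z+c_1re$. So it contains the segments of length $c_1r/2$ rising from the points of $\frac12(Z+\Delta)$.

By density, for small $r$ one of these segments lies over a point $y'\in S'$. That segment contains the point $(y',g(y')-\eta r^2/4)$. At this point $w>\tau+h$, by the second property of $S$. This contradicts $B\subset E(\tau+h)$.

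\emph{Step 5: conclusion.} By Steps 3 and 4, $\Sigma$ lies between the graphs of $q\pm o(r^2)$ in $B_r(Z_0)$. The two viscosity inequalities show that the graph of $q$ solves the equation at $Z_0$. After a dilation and a change of Cartesian coordinates, Proposition~\ref{prop:eps} applies for small $r$. So $Z_0$ is regular. Together with \eqref{eq:coarea} and Corollary~\ref{cor:infinity}, this gives $\cH^n(\Sing\Sigma)=0$.

At regular points of $\mathcal D$, \eqref{eq:ball} bounds the principal curvatures above by $C/|Dw|$. Their sum is positive, so $1+|\kappa|\le C/|Dw|$. The integral bound in \eqref{eq:ae} follows from \eqref{eq:coarea}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The hypothesis implies $0\in\Omega$. After inversion at $0$, the domain $\Omega^*$ satisfies the same hypothesis with $J$ replaced by $-J$. Let $\Phi_h$ be the flow of the Killing field $Y=(x-Jx,x_{n+1})$. For $h>0$, the set $\Phi_hE$ is the maximal solution for $\Phi_h\Omega^*\supset\Omega^*$, so it contains $E$. By Corollary~\ref{cor:infinity}, $Y$ points strictly out of $E$ near height $\delta$ if $\delta$ is small. Thus \eqref{eq:collar} holds with $s=ch$ for small $h$, and
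\begin{equation}\label{eq:star}
P_{\Phi_hE}\ge c_0h\qquad\text{on }E\cap\{x_{n+1}\ge\delta\}.
\end{equation}

In particular $\Phi_{-h}B_{ch}(Z)\subset E$ for all $Z$ in this set and all small $h$. This is a uniform cone condition with axis $-Y$. So $E$ is locally the region above a Lipschitz graph $t=v(y)$.

If $Z\in\Sigma$, then $\Phi_hZ$ is not interior to $\Phi_hE$. The ball given by \eqref{eq:star} therefore has $R-|Z-c|\le Ch$, and so $R\ge c_0/(2C)$. Letting $h\to0$ gives interior tangent balls of a fixed radius. Hence $v$ is semiconcave.

The supersolution property makes the mean curvature positive in the viscosity sense. So $\mathcal M^+(D^2v)\ge-C$ for a Pucci operator $\mathcal M^+$. The sup-convolutions of $v$ are $C^{1,1}$, are uniformly semiconcave, and satisfy the same inequality. Their Hessians are thus uniformly bounded, and $v\in C^{1,1}$. The curvatures now stay in a compact subset of $K$, where the equation is concave and uniformly elliptic. By the Evans--Krylov and Schauder theories \cite{CC}, $v$ is smooth. Corollary~\ref{cor:infinity} bounds the curvatures near infinity. The hypersurface $\Sigma$ is closed in $\HH$, hence complete.

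Let $E'$ be another smooth solution. Then $E'\subset E$ by maximality. For large $h$, the set $\Phi_{-h}E$ lies in the interior of $E'$. Suppose that a first contact occurs at some $h>0$. By the strong maximum principle, the two hypersurfaces share a component. Their ideal boundaries are disjoint, so this component is compact. At its highest point either all $\kappa_i\ge1$ or all $\kappa_i\le-1$, which contradicts $f=\sigma$. Hence $E\subset E'$.
\end{proof}

\section{A boundary with no smooth solution}\label{sec:example}

In this section we prove Theorem~\ref{thm:C}. We use the Klein ball in $\R^4\times\R^{n-3}$, with points $(X,Y)$. Let $r$ be the hyperbolic distance from the origin, and let $\tan\omega=|Y|/|X|$. A hypersurface invariant under $O(4)\times O(n-3)$ is generated by a curve in a quadrant of $\mathbb H^2$. Its principal curvatures are the curvature $k$ of this curve, a value $\mu_1$ of multiplicity $3$, and a value $\mu_2$ of multiplicity $n-4$. Put $\ell=p-4\ge3$ and
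\[
\lambda=k+3\mu_1+\ell\mu_2 .
\]
This is a $p$-fold sum. It is the least one when $k,\mu_1\le\mu_2$.

\subsection{A barrier for $\sigma=0$}
Let $s=\ell/3$, $x=\sqrt s\,|X|$, $y=|Y|$ and
\[
W=y^{7/2}-x^{7/2}.
\]
The zero set of $W$ is a cone $\{\omega=\omega_0\}$. Orient the level sets toward decreasing $W$. With $\Delta^2=y^5+sx^5$, their Euclidean curvatures are
\[
\mu_1=-\frac{sx^{3/2}}\Delta,\qquad\mu_2=\frac{y^{3/2}}\Delta,\qquad
k=-\frac{5s\,(xy)^{3/2}W}{2\Delta^3}.
\]
Thus $3\mu_1+\ell\mu_2=\ell(y^{3/2}-x^{3/2})/\Delta$ has the sign of $W$. Writing $y/x=e^{2a}$ and using $s\ge1$, we get
\begin{equation}\label{eq:3536}
\frac{|k|}{|3\mu_1+\ell\mu_2|}\le\frac{5\sinh(7|a|/2)}{12\sinh(3|a|/2)\cosh5a}\le\frac{35}{36}.
\end{equation}
In the Klein model the Euclidean and hyperbolic second fundamental forms are proportional, and the metric is stretched in the radial direction. So the hyperbolic curvatures are a common positive multiple of $(\vartheta k,\mu_1,\mu_2)$ with $0<\vartheta\le1$, and they also satisfy \eqref{eq:3536}. From now on all curvatures are hyperbolic. We conclude that the level sets have $F>0$ where $W>0$, and $\lambda<0$ where $W<0$.

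\subsection{A singular solution for small $\sigma$}
We look for a curve $\omega=\omega_0+z(r)$. Write a dot for $r\partial_r$ and a hat for multiplication by $r$. The scaled curvatures are smooth functions of $(r,z,\dot z,\ddot z)$ up to $r=0$.

Fix a bounded range of $r$. Near the scaled curvatures of the cone, $f(\hat\kappa)=\epsilon$ is equivalent for small $\epsilon>0$ to $\hat\lambda=h_\epsilon(\hat\mu_1,\hat\mu_2)$. By concavity of $f$, the function $h_\epsilon$ is convex and $0<h_\epsilon\le C\epsilon$. Hence $|Dh_\epsilon|\le C\epsilon$ on a smaller neighborhood. The equation becomes
\begin{equation}\label{eq:ode}
\hat\lambda-h_{\sigma r}(\hat\mu_1,\hat\mu_2)=0,
\end{equation}
and its left side has the sign of $F-\sigma$.

The equation $\hat\lambda=0$ has the solution $z=0$. Its linearization at $r=0$ is
\[
\ddot z+p\dot z+2(p-1)z=0,
\]
which is exponentially stable as $\log r$ increases. Solve \eqref{eq:ode} with zero initial data at $r_j$, and let $r_j\to0$. This gives a solution for all small $r>0$. By Gronwall's inequality it extends to any fixed interval $(0,R']$ once $\sigma$ is small, and
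\begin{equation}\label{eq:small}
|z|+|\dot z|+|\ddot z|\le C(R')\,\sigma .
\end{equation}

Fix $R$ so large that the cone has $|\kappa_i|<1/4$ for $r\ge R-1$, and that $\phi(r)=\sinh r/\tanh^{7/2}r$ satisfies $\phi(R)<\phi(R+1)$. At $r=R-1$ our curve has $-1/2<\mu_1<k<\mu_2<1/2$. Continue it by arclength as a solution of $f=\sigma$. Let $\alpha_1,\alpha_2$ be the logarithmic derivatives of the radii of the two sphere factors. They are initially positive. The Codazzi equations, the Gauss equation and the differentiated curvature equation give
\[
\mu_i'=\alpha_i(k-\mu_i),\qquad\alpha_1\alpha_2=1-\mu_1\mu_2,\qquad
k'=-c_1\mu_1'-c_2\mu_2',
\]
with $c_1,c_2>0$. So $k-\mu_1$ and $\mu_2-k$ solve a cooperative linear system and remain positive, as do the $\alpha_i$. Hence $\mu_1$ increases, $\mu_2$ decreases, and $\kappa$ stays in a compact subset of $K$. The curve therefore continues forever, with $|\kappa_i|<1/2$.

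Such a curve is properly embedded and has an ideal endpoint $\omega_\sigma$. By \eqref{eq:small}, $\omega_\sigma\to\omega_0$ as $\sigma\to0$. Let $E^0$ be the closed invariant region on the side of smaller $\omega$. Its boundary is smooth except at the origin. It is singular there, because it stays within a small angle of the cone. Let $\Omega=\{\omega>\omega_\sigma\}\subset S^n$, regarded as a bounded domain in $\R^n$ by stereographic projection.

\subsection{Uniqueness}
We use two comparison functions. Let $\chi(\omega)$ be a cutoff which equals $1$ near $\omega_0$ and vanishes near the axes. For $r\le R+1$ put
\[
W_\sigma(r,\omega)=W\big(r,\omega-\chi(\omega)z(r)\big).
\]
For small $\sigma$, the quantity $F-\sigma$ on the level sets of $W_\sigma$ has the sign of $W_\sigma$. Away from the cone this follows from \eqref{eq:3536} and \eqref{eq:small}. Near the cone, the left side of \eqref{eq:ode} vanishes on $\{W_\sigma=0\}$. Its $\omega$-derivative is within $O(\sigma)$ of its value for $\sigma=0$, which is uniformly positive by \eqref{eq:3536}.

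Next let $d$ be the signed hyperbolic distance from the generating curve, positive outside $E^0$. In a sufficiently narrow sector about $\omega_0$ with $r\ge R$, the function $d$ is smooth and the foot points have $r\ge R-1$. Its level sets have curvatures $(\kappa_i+\tanh d)/(1+\kappa_i\tanh d)$. Since $|\kappa_i|<1$, the quantity $F-\sigma$ on these level sets has the sign of $d$.

Let $\partial E$ be any viscosity solution of \eqref{eq:main} for this $\Omega$. As $\sigma\to0$, the upper limit of such sets is a $0$-subsolution. By Lemma~\ref{lem:barrier}, their limit points on $S^n$ lie in $\{W\le0\}$. Since $W$ has no positive interior maximum on a $0$-subsolution, we get $W\le o(1)$ on $E$. Likewise, $W$ has no negative interior minimum on the closure of the complement of $E$, so $W\ge-o(1)$ there. Thus the symmetric difference of $E$ and $E^0$ lies in $\{|W|\le o(1)\}$.

For fixed $\sigma$, the function $d$ tends to zero at infinity on this symmetric difference. Indeed, both sets obey Lemma~\ref{lem:barrier} for small balls, so they have the same blow-ups at ideal points, as in Corollary~\ref{cor:infinity}.

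Let $m_1\ge0$ be the supremum of $W_\sigma$ on $(E\setminus E^0)\cap\{r\le R+1\}$. Let $m_2\ge0$ be the supremum of $d$ on $(E\setminus E^0)\cap\{r\ge R\}$. The supremum over an empty set is taken to be $0$. Since $E$ is a subsolution, a positive $m_1$ is attained on $r=R+1$, and a positive $m_2$ is attained on $r=R$. At the relevant points of these two spheres, $d=(c+o(1))\phi(r)W_\sigma$ with a fixed constant $c>0$. Therefore
\[
m_2\le(c+o(1))\phi(R)\,m_1\le(1+o(1))\frac{\phi(R)}{\phi(R+1)}\,m_2 .
\]
For small $\sigma$ this forces $m_1=m_2=0$, so $E\subset E^0$. The same argument with $-W_\sigma$, $-d$ and the supersolution property gives $E^0\subset E$. A viscosity solution exists by Lemma~\ref{lem:perron}, so $\partial E^0$ is the only one. This proves Theorem~\ref{thm:C}. \qed

\makeatletter\def\@currentlabel{\ref{thm:A}}\label{thm:plateau}\makeatother

\end{document}
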